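\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\rank}{\mathsf{rank}}
\newcommand{\load}{\mathsf{load}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\sep}{\mathsf{sep}}
\newcommand{\cF}{\mathcal{F}}

\title{The minor-closed families with a constant\\ flow-cut gap for directed multicut}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In undirected graphs, excluding any fixed minor bounds the gap between minimum multicut and maximum multi-commodity flow. For directed graphs, Salmasi, Sidiropoulos and Sridhar proved a constant bound for series-parallel graphs and for bounded pathwidth, and asked whether constant flow-cut gaps hold in all minor-free families.

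We determine exactly which minor-closed families have a constant directed multicut gap. They are the families that exclude an \emph{iterated double fan}, an explicit planar graph of treewidth at most three. In every other minor-closed family the gap is $\Omega(\log n/\log\log n)$. The same condition characterizes the existence of $O(1)$-Lipschitz quasipartitions. The upper bound contains both known cases. It also covers $p$-outerplanar graphs, every family that excludes a series-parallel graph, and the $2$-sum closure of every finite family. Finally, we show that for concurrent flows with arbitrary demands the gap is unbounded already on directed series-parallel graphs.
\end{abstract}

\section{Introduction}

Flow-cut gaps measure how much of the max-flow/min-cut theorem survives when there are many commodities. They also determine what can be obtained by rounding the standard linear programs for cut problems. For undirected graphs, small gaps are closely tied to excluded minors. In this paper we find the corresponding excluded-minor theorem for multicuts in directed graphs. Minors always refer to the underlying undirected graph.

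\subsection{Multi-commodity flow-cut gaps}

Consider a digraph with edge capacities and source-sink pairs $(s_i,t_i)$. A \emph{multicut} is a set of edges that meets every path from $s_i$ to $t_i$, for all $i$. The \emph{multicut gap} is the minimum capacity of a multicut divided by the maximum total flow between the pairs. If the pairs have demands, the \emph{sparsity} of an edge set is its capacity divided by the demand that it separates. The \emph{concurrent gap} is the minimum sparsity divided by the largest $\eps$ for which an $\eps$ fraction of every demand can be routed at once. The gap of a family of graphs is the supremum over all instances whose underlying graph is in the family.

For undirected graphs both gaps are $\Theta(\log n)$ \cite{LR,GVY,LLR}. By the decomposition of Klein, Plotkin and Rao \cite{KPR}, the multicut gap is constant in every proper minor-closed family. Gupta, Newman, Rabinovich and Sinclair \cite{GNRS} conjectured the same for the concurrent gap. Proofs for planar graphs and for bounded treewidth have recently been announced \cite{OAI}.

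For general digraphs both gaps lie between $\tilde\Omega(n^{1/7})$ \cite{CK} and $n^{1/3+o(1)}$ \cite{BS}. For treewidth $t$, M\'emoli, Sidiropoulos and Sridhar \cite{MSS} bounded the multicut gap by $O(t\log n)$, and An and Filtser \cite{AF} did the same for the concurrent gap. For planar digraphs, Kawarabayashi and Sidiropoulos \cite{KS} obtained $O(\log^2n)$ and $O(\log^3n)$ respectively; see also \cite{CJ}.

The work closest to ours is that of Salmasi, Sidiropoulos and Sridhar \cite{SSS}. They asked whether directed flow-cut gaps are constant whenever a minor is excluded. They bounded the multicut gap by a constant for treewidth $2$ and for bounded pathwidth, using a separate argument for each, and they bounded the concurrent gap for trees and cycles.

We answer their question for the multicut gap in every minor-closed family. A \emph{double fan} is a path together with two more vertices, each adjacent to the whole path. The \emph{iterated double fan} $Z_{k,h}$ has two terminals, and is defined as follows. The graph $Z_{k,0}$ consists of its terminals and has no edges. The graph $Z_{k,h+1}$ has terminals $a,b$, vertices $z_0,\dots,z_k$ adjacent to both $a$ and $b$, and, for each $1\le l\le k$, a new copy of $Z_{k,h}$ with terminals $z_{l-1},z_l$. These graphs are planar and have treewidth at most $3$.

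\begin{theorem}\label{thm:main}
A minor-closed family $\cF$ has bounded directed multicut gap if and only if $Z_{k,h}\notin\cF$ for some $k,h$. If $\cF$ contains every $Z_{k,h}$, then its graphs with at most $n$ vertices have gap $\Omega(\log n/\log\log n)$.
\end{theorem}

\begin{corollary}\label{cor:examples}
The directed multicut gap is bounded
\begin{description}
\item{(1)} for every family that excludes a fixed graph of treewidth at most $2$;
\item{(2)} for $p$-outerplanar graphs, for every fixed $p$;
\item{(3)} for the closure under $2$-sums of any family that excludes a double fan.
\end{description}
If $H$ is $3$-connected, then $H$-minor-free graphs have bounded directed multicut gap if and only if $H$ is a minor of a double fan.
\end{corollary}

Bounded pathwidth is the case of (1) in which a tree is excluded. Series-parallel graphs are the case of (3) generated by a triangle. To our knowledge, no constant bound was known for $2$-outerplanar graphs or for $2$-sums of copies of $K_4$.

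\subsection{Cut problems in directed graphs}

Directed Multicut is the problem of finding a multicut of minimum capacity. In general digraphs it is hard to approximate within $2^{\log^{1-\eps}n}$ \cite{CK}. Our upper bound comes with a rounding algorithm.

\begin{theorem}\label{thm:alg}
Fix $k$ and $h$. There is a randomized polynomial-time algorithm for Directed Multicut on $Z_{k,h}$-minor-free graphs whose expected cost is $O_{k,h}(1)$ times the value of the standard LP relaxation.
\end{theorem}

\subsection{Quasimetric spaces and quasipartitions}

\paragraph{Random quasipartitions.}
Let $d$ be the shortest-path quasimetric of a digraph. Following \cite{MSS}, a \emph{quasipartition} is a reflexive and transitive relation $Q$ on the vertices. It is \emph{$r$-bounded} if $d(u,v)\le r$ for all $(u,v)\in Q$. A random $r$-bounded quasipartition is \emph{$\beta$-Lipschitz} if $\Pr[(u,v)\notin Q]\le\beta\, d(u,v)/r$ for all $u,v$. The upper bounds above follow from the next theorem.

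\begin{theorem}\label{thm:qp}
For all $k,h$ there is $\beta$ such that every $Z_{k,h}$-minor-free digraph with non-negative edge lengths has a $\beta$-Lipschitz random $r$-bounded quasipartition, for every $r>0$. For fixed $k,h$ it can be sampled in polynomial time.
\end{theorem}

\paragraph{Techniques.}
The graphs in Theorem~\ref{thm:qp} have bounded treewidth. Cutting around the bags of a tree decomposition is expensive because an edge lies in many nested regions, and each region may want to cut it. We attach to each edge a \emph{type}, which records the boundary vertices between which the edge matters. Each type has a \emph{rank}. A region may use the edge at its full length only if the rank increases there, or the edge stops mattering. We show that a long path on which no edge may be used runs along a double fan, and this is what increases the rank. Rank $h$ yields a $Z_{k,h}$ minor, so each edge is used a bounded number of times.

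The separate treatment of short and long routes through a region is related to the tight and slack paths of \cite{GNRS,SSS}. The induction in Section~\ref{sec:qp} is in the spirit of factorization forests \cite{Col,BP}. The pigeonhole argument of Lemma~\ref{lem:walk} is that of Brown's lemma \cite{Bro}. We make no attempt to optimize $\beta$.

\paragraph{Limitations.}
Theorem~\ref{thm:main} does not carry over to the concurrent gap. Undirected series-parallel graphs have a constant concurrent gap \cite{GNRS}, and directed ones do for uniform demands \cite{SSS}. With directions and arbitrary demands this fails.

\begin{theorem}\label{thm:sp}
Digraphs of treewidth $2$ with at most $n$ vertices have concurrent gap $\Omega(\sqrt{\log n}/\log\log n)$.
\end{theorem}

Hence $H$-minor-free digraphs have unbounded concurrent gap whenever $H$ has a $K_4$ minor. We do not classify the families whose concurrent gap is bounded.

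\subsection{Organization}
Section~\ref{sec:torsos} shows how to cut a family of nested regions at constant total cost. Section~\ref{sec:qp} deduces Theorem~\ref{thm:qp}, and Section~\ref{sec:app} gives the applications. Sections~\ref{sec:lower} and~\ref{sec:sp} contain the two lower bounds.

\section{Notation and preliminaries}

\paragraph{Directed graphs.}
For the upper bounds, $G$ is connected and contains both orientations of each edge, each with its own length $\ell(e)\ge0$. This loses no generality: components can be handled separately, and a missing orientation can be given a very large length and capacity zero. Distances $d$ are always measured in the whole of $G$. The distance from or to a set is the minimum over its elements. A \emph{geodesic} is a shortest path of $G$.

\paragraph{Tree decompositions.}
In Sections~\ref{sec:torsos} and~\ref{sec:qp}, $G$ has no $Z_{k,h}$ minor, where $k,h\ge1$. Since $Z_{k,h}$ is planar, $G$ has a rooted tree decomposition whose bags $B_x$ have size at most $w=w(k,h)$ \cite{RS}. It can be found in linear time \cite{Bod}. Assign each edge to one node whose bag contains both of its ends. Let $V_x$ be the union of the bags in the subtree of $x$, and let $E_x$ be the set of edges assigned to that subtree. The \emph{interior} of $x$ is $V_x\setminus B_x$. Every edge incident with the interior belongs to $E_x$. If neither of $x,y$ is an ancestor of the other, the interior of $x$ is disjoint from $V_y$.

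\paragraph{Torsos.}
Let $S$ be a set of nodes. The \emph{$S$-children} of $x\in S$ are the nodes of $S$ whose nearest proper ancestor in $S$ is $x$. The \emph{torso vertices} of $x$ are the vertices of $V_x$ that are not in the interior of any $S$-child of $x$. They include $B_x$, and $B_y$ for every node $y$ whose nearest proper ancestor in $S$ is $x$.

\section{Lipschitz cuts of nested torsos}\label{sec:torsos}

This section proves the following proposition. We first define types and ranks, and show that ranks are bounded. We then use them to define edge weights, and finally we describe the random cut.

\begin{proposition}\label{prop:local}
There is $\beta_0=\beta_0(k,h)$ with the following property. For every set $S$ of nodes and every $\Delta>0$, one can sample in polynomial time a set $F$ of edges such that:
\begin{description}
\item{(1)} $\Pr[e\in F]\le\beta_0\,\ell(e)/\Delta$ for every edge $e$;
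\item{(2)} if $x\in S$, $a\in B_x$, and $E_x\setminus F$ contains a path from a torso vertex $u$ of $x$ to a torso vertex $v$ of $x$, then $d(a,v)\le d(a,u)+\Delta$.
\end{description}
\end{proposition}

We use the constants
\[
\Gamma=300(k+h)w^3,\qquad M=4^w,\qquad \rho_i=\Gamma^{1+i(M+1)},\qquad K=\rho_{2w+2}.
\]
In this section ``child'' means $S$-child. Until the final proof we assume that $S$ is \emph{normalized}, meaning that
\begin{equation}\label{eq:gap}
d(u,v)\le K\ \Longrightarrow\ d(u,v)\le1\qquad\text{for all }x\in S\text{ and }u,v\in B_x .
\end{equation}

\subsection{Types and ranks}

A \emph{virtual arc} of $x\in S$ is a pair $(a,b)$ of distinct vertices of $B_x$ with $d(a,b)\le1$. Virtual arcs of different nodes are regarded as different objects. The \emph{torso arcs} of $x$ are the virtual arcs of its children, together with the edges $e\in E_x$ that have $\ell(e)\le1$ and lie in $E_y$ for no child $y$. An arc $q$ from $u$ to $v$ has length $d(q)=d(u,v)\le1$.

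A \emph{type} of $x$ is a pair $(I,O)$ of non-empty subsets of $B_x$ such that $d(a,b)\le1$ for all $a\in I$ and $b\in O$. A node has at most $M$ types. A virtual arc $(a,b)$ of $x$ \emph{carries} the type $(I,O)$ of $x$ if $a\in I$ and $b\in O$. Edges carry no types. A type is \emph{cyclic} if $d(O,I)\le1$. Otherwise it is \emph{acyclic}, and then $d(O,I)>K$ by \eqref{eq:gap}.

Let $\tau'=(I',O')$ be a type of a child of $x$. There are at most $2w$ numbers of the form $d(p,I')$ or $d(O',p)$ with $p\in B_x$. The \emph{index} of $\tau'$ is the least $i\in\{0,\dots,2w\}$ such that none of them lies in $(\rho_i,\rho_{i+1}]$. Put
\[
I=\{p\in B_x:d(p,I')\le\rho_i\},\qquad O=\{p\in B_x:d(O',p)\le\rho_i\}.
\]
If $I$ or $O$ is empty, then $\tau'$ \emph{dies}. Otherwise $\tau'$ \emph{lifts} to $(I,O)$, which is a type of $x$ by \eqref{eq:gap}, since $2\rho_i+1\le K$. By the choice of $i$, every $p\in B_x$ satisfies
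\begin{equation}\label{eq:index}
d(p,I')\le\rho_{i+1}\Rightarrow p\in I,\qquad d(O',p)\le\rho_{i+1}\Rightarrow p\in O .
\end{equation}
If $(I,O)$ is cyclic, then $d(O',I')\le2\rho_i+1$, so $\tau'$ is cyclic too.

Let $\tau$ be a type of $x$, let $i$ be an index, and let $g=\rho_i\Gamma^l$ with $0\le l<M$. Note that $\Gamma^2g\le\rho_{i+1}\le K$. A \emph{chain} for $\tau$ with parameters $i,g$ is a sequence of torso arcs $(u_1,v_1),\dots,(u_n,v_n)$ of $x$ such that
\begin{itemize}
\item each $(u_m,v_m)$ carries a type $\tau_m$ that has index $i$ and lifts to $\tau$, and
\item $d(v_m,u_{m+1})\le g$ for all $m<n$.
\end{itemize}
The chain is \emph{long} if $d(u_1,v_n)>(\Gamma-2)g$.

We define ranks from the leaves upwards. A cyclic type has rank $-1$. For an acyclic type $\tau$, let $j$ be the maximum of $0$ and the ranks of the types that lift to $\tau$. We set $\rank(\tau)=j+1$ if $\tau$ has a long chain in which every $\tau_m$ has rank $j$, and $\rank(\tau)=j$ otherwise. Lifting never decreases the rank. A type is \emph{stuck} if it lifts to a type of the same rank.

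\begin{lemma}\label{lem:walk}
Let $i$ be an index, and consider a walk from $s$ to $t$ along torso arcs of $x$. Let $L$ be the total length of those of its arcs that carry no stuck type of index at most $i$. Then $d(s,t)\le(L+1)\rho_{i+1}/\Gamma$.
\end{lemma}

\begin{proof}
First, a chain for $\tau=(I,O)$ in which every $\tau_m$ is stuck is not long. If $\tau$ is acyclic, this follows from the definition of rank. If $\tau$ is cyclic, take $b\in O$ and $a\in I$ with $d(b,a)\le1$. Then $d(u_1,v_n)\le d(u_1,b)+1+d(a,v_n)\le2g+3$.

Arcs have length at most $1$, so the walk splits into at most $L+1$ subwalks, each with $L\le2$. It therefore suffices to show that $L\le2$ implies $d(s,t)\le\rho_i\Gamma^M=\rho_{i+1}/\Gamma$.

Number the types of $x$ by integers $0\le l<M$. Give a stuck type the label $(i',l)$ if it has index $i'$ and lifts to type number $l$. Order the labels lexicographically. We prove the following by induction on $(i',l)$: if the arcs of a walk that carry no stuck type with label at most $(i',l)$ have total length at most $2$, then its ends are at distance at most $\Gamma g$, where $g=\rho_{i'}\Gamma^l$.

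Remove from the walk the arcs that carry a stuck type with label $(i',l)$. The ends of each remaining subwalk are at distance at most $g$. This holds by induction, or, for the first label, because $2\le g$. The removed arcs, if there are any, therefore form a chain, and this chain is not long. So the ends of the walk are at distance at most $g+(\Gamma-2)g+g$. The label $(i,M-1)$ gives the lemma.
\end{proof}

\subsection{From ranks to minors}

Let $(I,O)$ be an acyclic type of $x$. A \emph{$j$-model} for it, with \emph{roots} $a\in I$ and $b\in O$, is a family of branch sets of a $Z_{k,j}$ minor of $G$ with the following properties. The branch sets of the two terminals, called the \emph{first} and the \emph{last}, contain $a$ and $b$ respectively. Every vertex $z\ne a,b$ of the model is in the interior of $x$. Moreover, whenever $p,p'\in B_x$ and $d(p,z)+d(z,p')\le2$, we have:
\begin{description}
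\item{(M1)} $d(a,p')\le1$ and $d(p,b)\le1$;
\item{(M2)} $p'\in O$ unless $z$ is in the first branch set, and $p\in I$ unless $z$ is in the last.
\end{description}
The type is \emph{$j$-rich} if for all $a\in I$ and $b\in O$ it has a $j$-model with roots $a^\circ,b^\circ$ such that $d(a,a^\circ)\le1$ and $d(b^\circ,b)\le1$. Every acyclic type is $0$-rich, using the branch sets $\{a\}$ and $\{b\}$.

Conditions (M1) and (M2) control how other walks can meet a model. A walk in $G$ between torso vertices of $x$ is \emph{taut} if each of its visits to the interior of a child $y$ lies on a subwalk of length at most $2$ with both ends in $B_y$. Every walk of length at most $2$ between torso vertices is taut. By \eqref{eq:gap}, every geodesic of length at most $K$ between torso vertices is taut, even with $1$ in place of $2$. Hence a prefix of one such geodesic followed by a suffix of another is also taut.

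\begin{lemma}\label{lem:contact}
Consider a model with roots $u,v$ for a type $(I',O')$ of a child of $x$. Suppose that a taut walk from $s$ to $t$ of length at most $\Lambda$ contains a vertex $z$ of the model. Then $d(u,t)\le\Lambda+1$ and $d(s,v)\le\Lambda+1$. If $z$ is not in the first branch set, then $d(O',t)\le\Lambda$. If $z$ is not in the last, then $d(s,I')\le\Lambda$.
\end{lemma}

\begin{proof}
If $z$ is a root, use $d(u,v)\le1$. Otherwise apply (M1) and (M2) to the ends of the subwalk through $z$ given by tautness.
\end{proof}

\begin{lemma}\label{lem:lift}
If a $j$-rich type $(I',O')$ lifts to the type $(I,O)$ of $x$, then $(I,O)$ is $j$-rich.
\end{lemma}

\begin{proof}
Let $i$ be the index, and let $a\in I$ and $b\in O$. The type $(I',O')$ has a $j$-model with roots $u,v$ such that $d(a,u)\le\rho_i+1$ and $d(v,b)\le\rho_i+1$. Take a geodesic from $a$ to $u$, and let $P$ be its part from its last vertex $a^\circ$ in $B_x$. Take a geodesic from $v$ to $b$, and let $P'$ be its part up to its first vertex $b^\circ$ in $B_x$. By \eqref{eq:gap} and \eqref{eq:index} we have $d(a,a^\circ)\le1$, $d(b^\circ,b)\le1$, $a^\circ\in I$ and $b^\circ\in O$. All other vertices of $P$ and $P'$ are in the interior of $x$.

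Since $d(O',I')>K$, the paths $P$ and $P'$ are disjoint. For the same reason, Lemma~\ref{lem:contact} shows that $P$ meets the model only in the first branch set, and $P'$ only in the last. Add $P$ and $P'$ to these two branch sets.

Let $z,p,p'$ be as in the definition of a model. If $z\in P$, then $d(a^\circ,p')$ and $d(p,I')$ are at most $\rho_i+3$. So $d(a^\circ,p')\le1$ and $p\in I$, and the latter gives $d(p,b^\circ)\le1$. The case $z\in P'$ is symmetric. If $z$ is in the old model, apply Lemma~\ref{lem:contact} to a walk of length at most $2$ from $p$ through $z$ to $p'$. It shows that $d(a^\circ,p')$ and $d(p,b^\circ)$ are at most $\rho_i+4$, which gives (M1) by \eqref{eq:gap}. Its last two statements give (M2) by \eqref{eq:index}.
\end{proof}

The next lemma is the main step of the proof.

\begin{lemma}\label{lem:fan}
If a type $(I,O)$ of $x$ has a long chain in which every $\tau_m$ is $j$-rich, then $(I,O)$ is $(j+1)$-rich.
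\end{lemma}

\begin{proof}
Write $\tau_m=(I_m,O_m)$, and call the arcs $(u_m,v_m)$ \emph{stations}. By passing to a shortest long subchain of consecutive stations, we may assume that
\begin{equation}\label{eq:short}
d(u_m,v_{m'})\le\Gamma g\qquad\text{for all }m\le m'.
\end{equation}
Fix $a\in I$ and $b\in O$. Since $\rho_i\le g$, we have $d(a,v_m)\le g+1$ and $d(u_m,b)\le g+1$. Hence $d(v_m,b)\le3g$ for $m<n$.

\medskip\noindent\emph{Rerouting the chain.}
Let $W$ be the walk through $u_1,v_1,u_2,\dots,v_n$ along geodesics, and let $J_m$ be its part from $u_m$ to $v_m$. Fix a tree of shortest paths directed towards $b$, and let $T_m$ be the path from $v_m$ to $b$ in this tree.

We build a new walk, which begins with $J_1$. Suppose that it has reached $v_m$, with $m<n$. Take the latest position on $W$ that is occupied by a vertex of $T_m$, and call that vertex the \emph{target} of $m$. If no $J_{m'}$ begins at or after this position, stop. Otherwise follow $T_m$ to the target, follow $W$ from this position to the beginning of the first such $J_{m'}$, and traverse $J_{m'}$.

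Discard the stations that were skipped, and renumber the others $1,\dots,r$. Let $L_m$ be the part of the new walk from $v_m$ to $u_{m+1}$. It is taut and has length at most $5g$. The end of $W$ is at distance at most $3g+1$ from $v_r$, so $d(u_1,v_r)>(\Gamma-6)g$. We claim that
\begin{equation}\label{eq:B}
T_m\text{ is disjoint from }L_{m'}\text{ and }J_{m'+1}\text{ for all }m'>m .
\end{equation}
The portions of these walks that follow $W$ lie strictly beyond the position of the target of $m$, so they avoid $T_m$. If $T_m$ met the portion of $L_{m'}$ that follows $T_{m'}$, then $T_m$ would contain the target of $m'$, because both are paths to the root of one tree. That target also occupies a later position. This proves \eqref{eq:B}.

\medskip\noindent\emph{Selecting stations.}
Put $f(z)=d(u_1,z)$ and $N=(3k+2)w^3$. For $1\le\nu\le N$, the $\nu$-th \emph{milestone} is the first station $m$ with $f(v_m)\ge50g\nu$. Since $f(v_{m+1})\le f(v_m)+6g$, it satisfies $f(v_m)<50g\nu+6g$. As $50N+6\le\Gamma-6$, all $N$ milestones exist, and none of them is station $1$ or $r$.

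For each milestone $m$, choose a geodesic from $a$ to $v_m$. Record its last vertex in $B_x$, and the first vertex of $T_m$ in $B_x$. The milestones have distinct heads, so each child of $x$ supplies at most $w$ of them. We can therefore select $3k+2$ milestones
\[
\alpha_0<\beta_0<\gamma_1<\alpha_1<\beta_1<\dots<\gamma_k<\alpha_k<\beta_k
\]
that come from distinct children and have the same two recorded vertices $a^\circ,b^\circ$. Let $P_l$ be the chosen geodesic from $a^\circ$ to $v_{\alpha_l}$, and let $P'_l$ be the part of $T_{\beta_l}$ from $v_{\beta_l}$ to $b^\circ$. We call these paths \emph{spokes}. By \eqref{eq:gap}, $d(a,a^\circ)\le1$ and $d(b^\circ,b)\le1$. Also $d(a^\circ,u_{\alpha_0+1})\le7g$ and $d(v_{\beta_0},b^\circ)\le3g$, so $a^\circ\in I$ and $b^\circ\in O$ by \eqref{eq:index}.

For each $m=\gamma_l$, take a $j$-model $R_l$ for $\tau_m$ with roots $u_m^\circ,v_m^\circ$ such that $d(u_m,u_m^\circ)\le1$ and $d(v_m^\circ,v_m)\le1$. In the sequence $J_1,L_1,J_2,\dots,J_r$, replace $J_m$ by three terms: a geodesic from $u_m$ to $u_m^\circ$, the model $R_l$, and a geodesic from $v_m^\circ$ to $v_m$. Call the terms of the resulting sequence \emph{pieces}. The \emph{center} of station $m$ is $R_l$ if $m=\gamma_l$, and $J_m$ otherwise. The \emph{spine} is the part of the sequence from $v_{\alpha_0}$ to $v_{\beta_k}$.

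Each piece or spoke $X$ has two ends $s(X)$ and $t(X)$; the ends of a model are its roots. We use two facts.
\begin{description}
\item{(a)} If two different pieces or spokes $X,Y$ intersect, then $d(s(X),t(Y))\le10g$.
\item{(b)} If $y$ is an end of a piece after the center of station $m$, then $d(O_m,y)\le2\Gamma g$. If $y'$ is an end of a piece before that center, then $d(y',I_m)\le2\Gamma g$. Consequently $d(y,y')>10g$.
\end{description}
For two walks, (a) holds because each has length at most $5g$. For a walk and a model it follows from Lemma~\ref{lem:contact}. Two models belong to different children, so they can share only roots. The two upper bounds in (b) follow from \eqref{eq:short}. The last statement of (b) holds because $d(O_m,I_m)>K$.

\medskip\noindent\emph{The spine.}
The models $R_1,\dots,R_k$ divide the rest of the spine into walks $W_0,\dots,W_k$, where $W_l$ contains $v_{\alpha_l}$ and $v_{\beta_l}$. By (a) and (b), two pieces on opposite sides of a center are disjoint. Hence the walks $W_l$ are pairwise disjoint, the models are pairwise disjoint, and $W_l$ can meet only the models $R_l$ and $R_{l+1}$. By Lemma~\ref{lem:contact}, (b) and $d(O_m,I_m)>K$, the walk $W_l$ meets $R_l$ only in its last branch set and $R_{l+1}$ only in its first. Let $C_l$ be the union of $W_l$ with these two branch sets, or with the one that exists if $l\in\{0,k\}$. The sets $C_0,\dots,C_k$ are connected, pairwise disjoint, and disjoint from the remaining branch sets of the models.

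\medskip\noindent\emph{The spokes.}
Call a piece of the spine \emph{early} if it precedes $W_l$, and \emph{late} if it follows $W_l$. We show that $P_l$ and $P'_l$ meet no such piece $Y$.
\begin{itemize}
\item Suppose that $P_l$ meets $Y$. Then $d(s(Y),v_{\alpha_l})\le10g$ by (a). If $Y$ is late, this contradicts (b) for station $\beta_l$. If $Y$ is early and $\gamma_l$ is the $\nu$-th milestone, then $f(s(Y))<50g\nu+6g$. This contradicts $f(v_{\alpha_l})\ge50g(\nu+1)$.
\item Suppose that $P'_l$ meets $Y$. Then $d(v_{\beta_l},t(Y))\le10g$ by (a). If $Y$ is early, this contradicts (b) for station $\alpha_l$. If $Y$ is late, then by \eqref{eq:B} it is one of the three pieces of a station $\gamma_{l'}>\beta_l$. So $f(v_{\gamma_{l'}})\le f(v_{\beta_l})+11g$, which is impossible for two milestones.
\end{itemize}
Also $P_l$ and $P'_{l'}$ are disjoint, since otherwise $d(v_{\beta_{l'}},v_{\alpha_l})\le10g$. If $\alpha_l<\beta_{l'}$, this contradicts (b) for station $\beta_{l'}$. If $\beta_{l'}<\alpha_l$, it contradicts the spacing of the milestones.

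\medskip\noindent\emph{The new model.}
Let $z$ be a vertex of some $W_l$. There are stations $m,m'$ with
\begin{equation}\label{eq:near}
d(v_m,z)\le7g\qquad\text{and}\qquad d(z,u_{m'})\le7g .
\end{equation}
If $z$ were in $B_x$, then \eqref{eq:index} would give $z\in I\cap O$. This is impossible, because $(I,O)$ is the lift of an acyclic type. So each $W_l$ starts in $V_x$ and avoids $B_x$. It follows that the whole spine lies in the interior of $x$. So do the spokes, apart from $a^\circ$ and $b^\circ$.

Let the first branch set be the union, over $l$, of the part of $P_l$ strictly before its first vertex in $C_l$. Let the last branch set be the union of the parts of the $P'_l$ strictly after their last vertices in $C_l$. These two sets are connected, disjoint from each other and from the spine, and adjacent to every $C_l$. Together with the $C_l$ and the remaining branch sets of the $R_l$, they form a $Z_{k,j+1}$ minor with roots $a^\circ,b^\circ$.

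It remains to check (M1) and (M2). Let $z$ lie on a spoke or spine piece $X$, and let $d(p,z)+d(z,p')\le2$ with $p,p'\in B_x$. Then $d(s(X),p')\le6g$; if $X$ is a model, this uses Lemma~\ref{lem:contact}. If $z$ is in the first branch set, we may take $X=P_l$, and \eqref{eq:gap} gives $d(a^\circ,p')\le1$. Otherwise we may take $X$ to be a spine piece or some $P'_l$. Then $s(X)$ satisfies \eqref{eq:near}, so $p'\in O$ by \eqref{eq:index}, and again $d(a^\circ,p')\le1$. The statements about $p$ follow in the same way from $d(p,t(X))\le6g$.
\end{proof}

\begin{lemma}\label{lem:rank}
Every type has rank at most $h-1$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:lift} and~\ref{lem:fan} and induction from the leaves, a type of rank $j\ge0$ is $j$-rich. So $G$ has a $Z_{k,j}$ minor, which forces $j<h$.
\end{proof}

\subsection{Weights}

Let $q=(u,v)$ be a torso arc of $x$, and let $p=(a,b)$ be a virtual arc of $x$. We say that $q$ is \emph{free} if it carries no stuck type. A stuck type \emph{blocks} $q$ for $p$ if $q$ carries it and $p$ does not carry its lift. Define
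\[
\kappa(q,p)=\begin{cases}
1&\text{if }d(a,u)\le\rho_0\text{ and }d(v,b)\le\rho_0,\\
0&\text{if some type blocks $q$ for $p$},\\
2/\Gamma&\text{otherwise.}
\end{cases}
\]
In the first case, every type carried by $q$ lifts to a type carried by $p$. So the cases do not overlap.

An \emph{ascent} is a sequence of arcs $p_0,\dots,p_m$ such that, for each $j\ge1$, $p_{j-1}$ is a torso arc and $p_j$ is a virtual arc of the same node. Its value is $\prod_j\kappa(p_{j-1},p_j)$. Let $\pi(q,q')$ be the largest value of an ascent from $q$ to $q'$. Thus $\pi(q,q)=1$, and we put $\pi(q,q')=0$ if there is no ascent. For an edge $e$ with $\ell(e)\le1$, define
\[
\lambda_q(e)=\pi(e,q)\,\ell(e),\qquad
\mu_x(e)=\max\{\lambda_q(e): q\text{ is a free torso arc of }x\}.
\]
An empty maximum is $0$. The function $\mu_x$ is the share of the edge lengths that $x$ will use.

A path in $E_x$ is \emph{tame} for $x$ if its edges have length at most $1$, and the following holds for every proper descendant $y\in S$ of $x$: each subpath in $E_y$ from a vertex $u\in B_y$ to a vertex $v\in B_y$ has $d(u,v)\le1$.

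Consider a tame path between torso vertices. Replace each maximal subpath in $E_y$, for each child $y$, by the virtual arc of $y$ with the same ends. This gives a walk along torso arcs, which we call the \emph{trace} of the path. Each replaced subpath is tame for its child.

\begin{lemma}\label{lem:feasible}
Let $P$ be a tame path for $x$ from a torso vertex $s$ to a torso vertex $t$.
\begin{description}
\item{(1)} If $p=(s,t)$ is a virtual arc of $x$, then $\lambda_p(P)\ge d(s,t)$.
\item{(2)} $\mu_x(P)\ge d(s,t)/D-1$, where $D=\rho_{2w+1}/\Gamma$.
\end{description}
\end{lemma}

\begin{proof}
We use induction from the leaves. By (1) for the children, the subpath of $P$ that corresponds to an arc $q$ of the trace has $\lambda_q$-length at least $d(q)$. This also holds when $q$ is an edge. So $\mu_x(P)$ is at least the total length of the free arcs of the trace, and (2) follows from Lemma~\ref{lem:walk} with $i=2w$.

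Similarly $\lambda_p(P)\ge\sum_q\kappa(q,p)d(q)$, where the sum is over the trace. If the arcs that are not blocked for $p$ have total length at least $\Gamma/2$, then this sum is at least $1\ge d(s,t)$.

Suppose that some arc of the trace is blocked. Among all types that block an arc of the trace, take one with the largest index $i$, and let it block $(u,v)$. By \eqref{eq:index}, either $d(s,u)>\rho_{i+1}$ or $d(v,t)>\rho_{i+1}$. Apply Lemma~\ref{lem:walk} to the corresponding part of the trace. Its arcs that carry no stuck type of index at most $i$ have total length greater than $\Gamma-1$. By the choice of $i$ they are not blocked, so we are done.

In the remaining case no arc is blocked, and the trace has length less than $\Gamma/2<\rho_0$. Then every $\kappa(q,p)$ equals $1$, and (1) follows from the triangle inequality.
\end{proof}

\begin{lemma}\label{lem:load}
For every edge $e$ with $\ell(e)\le1$, we have $\sum_{x\in S}\mu_x(e)\le2(h+2)\ell(e)$.
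\end{lemma}

\begin{proof}
For an arc $q$, let
\[
\load(q)=\sum_{x\in S}\max\{\pi(q,q'):q'\text{ is a free torso arc of }x\}.
\]
We prove that $\load(q)\le2(h+2)$, by induction from the top. Virtual arcs of the topmost nodes of $S$ have load $0$.

Let $q=(u,v)$ be a torso arc of $x_1$, and let $x_2,x_3,\dots$ be the successive ancestors of $x_1$ in $S$. Put $\tau_0=(\{u\},\{v\})$. Let $\tau_j$ be the lift of $\tau_{j-1}$ to $x_j$, for as long as the lift exists. If $q$ is an edge, we define the lift of $\tau_0$ by the same formulas as for a type. Call $j$ a \emph{promotion} if $\tau_{j-1}$ exists and is not a stuck type. In particular, $1$ is a promotion when $q$ is an edge. Ranks do not decrease and lie between $-1$ and $h-1$, and the sequence dies at most once. So there are at most $h+2$ promotions.

Consider an ascent $q=p_0,\dots,p_{m-1}$ of positive value that ends in a free torso arc of $x_m$. Suppose first that $p_j$ carries $\tau_j$ for all $1\le j<m$. Then $m$ is a promotion, because $p_{m-1}$ is free. Such ascents contribute at most $h+2$ to $\load(q)$.

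Otherwise, let $j\ge1$ be least such that $\tau_j$ does not exist or is not carried by $p_j$. Then $\kappa(p_{j-1},p_j)\ne1$, so $\kappa(p_{j-1},p_j)=2/\Gamma$. Moreover $j$ is a promotion, since otherwise $\tau_{j-1}$ would block $p_{j-1}$ for $p_j$. The value of the ascent is at most $(2/\Gamma)\,\pi(p_j,p_{m-1})$, and there are at most $(h+2)w^2$ possibilities for $p_j$. Hence
\[
\load(q)\le(h+2)+(h+2)w^2\cdot\frac2\Gamma\cdot2(h+2)\le2(h+2),
\]
since $\Gamma\ge4(h+2)w^2$.
\end{proof}

\subsection{Computing the random cut}

\begin{description}
\item{\textbf{Input:}} The digraph $G$, its tree decomposition, and a normalized set $S$.
\item{\textbf{Output:}} A random set $F$ of edges.
\item{\textbf{Step 1.}} Compute the ranks and the weights $\mu_x$. Let $F=\{e:\ell(e)>1\}$.
\item{\textbf{Step 2.}} For each $x\in S$, descendants first, and for each $a\in B_x$, do the following.
\begin{description}
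\item{\textbf{Step 2.1.}} Let $\delta$ be the distance in $(V_x,E_x\setminus F)$ with edge lengths $\mu_x$. For $v\in V_x$, let $\psi(v)$ be the minimum of $d(a,u)/D+\delta(u,v)$ over the torso vertices $u$ of $x$.
\item{\textbf{Step 2.2.}} Choose $\xi\in[0,1)$ uniformly. Add to $F$ every edge $(u,v)\in E_x\setminus F$ with $\psi(u)<\infty$ and $\lfloor\psi(v)+\xi\rfloor>\lfloor\psi(u)+\xi\rfloor$.
\end{description}
\end{description}

\paragraph{Analysis.}
The running time is polynomial. Each node has a bounded number of types, testing for a long chain is a reachability problem, and $\pi$ is computed by dynamic programming.

\begin{lemma}\label{lem:normalized}
Each edge $e$ is in $F$ with probability at most $(1+2w(h+2))\ell(e)$. Property (2) of Proposition~\ref{prop:local} holds with $\Delta=K$.
\end{lemma}

\begin{proof}
The probability bound is trivial if $\ell(e)>1$. Otherwise, as long as $e\notin F$, the function $\psi$ increases by at most $\mu_x(e)$ along $e$. So one execution of Step~2.2 removes $e$ with probability at most $\mu_x(e)$. Lemma~\ref{lem:load} gives the bound.

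We prove property (2) from the leaves upwards. Suppose that it holds for the proper descendants $y\in S$ of $x$. If a path in $E_y\setminus F$ goes from $u\in B_y$ to $v\in B_y$, then taking $a=u$ gives $d(u,v)\le K$, and hence $d(u,v)\le1$. So when $x$ is processed, every path in $E_x\setminus F$ is tame. By Lemma~\ref{lem:feasible}(2), every torso vertex $v$ satisfies
\[
d(a,v)/D-1\le\psi(v)\le d(a,v)/D .
\]
A path from a torso vertex $u$ to a torso vertex $v$ that survives Step~2.2 has $\psi(v)<\psi(u)+1$. Therefore $d(a,v)\le d(a,u)+2D$, and $2D\le K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Scale the lengths so that $\Delta=K^{w^2}$. A bag has fewer than $w^2$ ordered pairs of distinct vertices. So for each $x\in S$ we can choose $0\le c<w^2$ such that no distance between vertices of $B_x$ lies in $(K^c,K^{c+1}]$. This splits $S$ into at most $w^2$ classes, and class $c$ is normalized for the lengths $\ell/K^c$. A torso vertex of $x$ with respect to $S$ is also a torso vertex of $x$ with respect to its class. Apply Lemma~\ref{lem:normalized} to each class and take the union of the cuts. This proves the proposition with $\beta_0=w^2(1+2w(h+2))K^{w^2}$.
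\end{proof}

\section{Lipschitz quasipartitions of digraphs with no iterated double fan}\label{sec:qp}

We now prove Theorem~\ref{thm:qp}. Proposition~\ref{prop:local} controls paths between vertices of one torso. We show that a bounded number of choices of $S$ suffices to control all paths.

Let $y$ be an ancestor of $y'$, possibly equal to $y'$, and write $[y,y']$ for the tree path between them. Let $\nu(y,y')$ be the maximum number of vertex-disjoint geodesics that start in $B_y$ and end in $B_{y'}$. A single vertex counts as a geodesic. Then $1\le\nu(y,y')\le w$. Bags are separators and subpaths of geodesics are geodesics, so $\nu$ does not decrease when $[y,y']$ is replaced by a subinterval.

\subsection{Algorithm}

\begin{description}
\item{\textbf{Input:}} A $Z_{k,h}$-minor-free digraph $G$ with edge lengths, and $r>0$.
\item{\textbf{Output:}} A random $r$-bounded quasipartition $Q$.
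\item{\textbf{Step 1.}} Compute the tree decomposition, and put $\Delta=r/(2(16w)^w)$.
\item{\textbf{Step 2.}} For $1\le j\le w+1$, define a set $S_j$ of nodes from the top down. The root is in $S_j$. Any other node $x$ is in $S_j$ if and only if $\nu(y,x)<j$, where $y$ is its nearest proper ancestor in $S_j$.
\item{\textbf{Step 3.}} Apply Proposition~\ref{prop:local} to each $S_j$, with parameter $\Delta$.
\item{\textbf{Step 4.}} Repeat Steps 2 and 3 with all edges of $G$ reversed.
\item{\textbf{Step 5.}} Let $F$ be the set of edges of $G$ chosen in Steps 3 and 4. Return the reachability relation $Q$ of $G-F$.
\end{description}

Note that $S_{w+1}$ contains every node.

\subsection{Analysis of the algorithm}

\begin{lemma}\label{lem:down}
If $P$ is a path in $E_x\setminus F$ from $s\in B_x$ to $t$, then $d(s,t)\le(16w)^w\Delta$.
\end{lemma}

\begin{proof}
Choose a node $x'$ in the subtree of $x$ with $t\in B_{x'}$. For $y\in[x,x']$, let $q_y$ be the last vertex of $P$ in $B_y$. These vertices appear on $P$ in the order of the nodes, and $q_{x'}=t$. The part of $P$ after $q_y$ lies in $E_y$. Proposition~\ref{prop:local} for $S_{w+1}$ gives $d(s,q_x)\le\Delta$, and
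\begin{equation}\label{eq:step}
d(q_y,q_{y'})\le\Delta\qquad\text{when $y$ is the parent of $y'$.}
\end{equation}
Put $\gamma_j=(16w)^{w+1-j}$. We prove by downward induction on $j$ that every subinterval $[y,y']$ of $[x,x']$ satisfies
\begin{equation}\label{eq:claim}
\nu(y,y')\ge j\ \Longrightarrow\ d(q_y,q_{y'})\le(\gamma_j-1)\Delta .
\end{equation}
The case $j=1$ gives the lemma, and the case $j=w+1$ is vacuous. Assume \eqref{eq:claim} for $j+1$, and write $\gamma=\gamma_{j+1}$.

Call $[y,y']$ a \emph{block} if no node of $S_{j+1}$ lies strictly between $y$ and $y'$. A block satisfies $d(q_y,q_{y'})\le\gamma\Delta$. Indeed, suppose $y\ne y'$ and let $y''$ be the parent of $y'$. Either $y''=y$, or $\nu(y,y'')\ge j+1$ by the definition of $S_{j+1}$. Now apply the induction hypothesis and \eqref{eq:step}.

Next, suppose that $[y,y']$ contains no node of $S_j$, except possibly $y$. We claim that
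\begin{equation}\label{eq:piece}
d(q_y,q_{y'})\le\bigl(j(4\gamma+1)+2\gamma\bigr)\Delta .
\end{equation}
Let $z_1,\dots,z_m$ be the nodes of $S_{j+1}$ in $[y,y']$, in order. If $m\le1$, then the interval consists of at most two blocks. So let $m\ge2$.

Let $y^*$ be the nearest ancestor of $y'$ in $S_j$. There are $j$ disjoint geodesics $P_1,\dots,P_j$ from $B_{y^*}$ to $B_{y'}$. The \emph{$i$-th segment} of $P_c$ is its part from its last vertex in $B_{z_i}$ to its last vertex in $B_{z_{i+1}}$. For each $i<m$, choose a geodesic from $q_{z_i}$ to $q_{z_{i+1}}$. It has length at most $\gamma\Delta$. Since $\nu(z_i,z_{i+1})\le j$, it meets the $i$-th segment of some $P_{c(i)}$, say at the vertex $o_i$.

Suppose that $i<i'$ and $c(i)=c(i')$, and let $a\in B_{y^*}$ be the first vertex of $P_{c(i)}$. The part of $P$ from $q_{z_{i+1}}$ to $q_{z_{i'}}$ lies in $E_{y^*}\setminus F$, and its ends are torso vertices of $y^*$ with respect to $S_j$. Also $o_i$ is no later than $o_{i'}$ on the geodesic $P_{c(i)}$. So Proposition~\ref{prop:local} gives
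\[
d(o_i,o_{i'})=d(a,o_{i'})-d(a,o_i)\le d(a,q_{z_{i'}})-d(a,q_{z_{i+1}})+2\gamma\Delta\le(2\gamma+1)\Delta .
\]
Hence $d(q_{z_i},q_{z_{i'+1}})\le(4\gamma+1)\Delta$, and this also holds when $i'=i$. Start at $z_1$, and repeatedly jump from $z_i$ to $z_{i'+1}$, where $i'$ is the last index with $c(i')=c(i)$. We reach $z_m$ in at most $j$ jumps. Adding the blocks $[y,z_1]$ and $[z_m,y']$ proves \eqref{eq:piece}.

Finally, an interval with $\nu(y,y')\ge j$ contains at most one node of $S_j$. It is therefore covered by two intervals as in \eqref{eq:piece} and one step as in \eqref{eq:step}. Since $2(j(4\gamma+1)+2\gamma)+1\le16w\gamma-1$, we obtain \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qp}]
Let $P$ be a path from $u$ to $v$ in $G-F$. The nodes whose bags meet $P$ form a subtree; let $x$ be its top node. Then $P$ lies in $E_x$ and contains a vertex $s\in B_x$. Lemma~\ref{lem:down} gives $d(s,v)\le r/2$. The same lemma for the reversed digraph gives $d(u,s)\le r/2$. So $Q$ is $r$-bounded.

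Each edge $e$ is in $F$ with probability at most $\beta\,\ell(e)/r$, where $\beta=4(w+1)(16w)^w\beta_0$. A union bound along a geodesic from $u$ to $v$ gives $\Pr[(u,v)\notin Q]\le\beta\,d(u,v)/r$.
\end{proof}

\section{Applications to directed cut problems}\label{sec:app}

\paragraph{Directed Multicut.}
Let $c$ denote the capacities. The LP relaxation minimizes $\sum_ec(e)\ell(e)$ over lengths $\ell\ge0$ with $d(s_i,t_i)\ge1$ for all $i$. By duality, its value is the maximum total flow.

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Solve the relaxation, and run the algorithm of Section~\ref{sec:qp} with $r=1/2$. The set $F$ is a multicut, and its expected capacity is at most $2\beta\sum_ec(e)\ell(e)$.
\end{proof}

This proves the ``if'' direction of Theorem~\ref{thm:main}. The other direction is proved in Section~\ref{sec:lower}.

\paragraph{Particular families.}
We now derive the corollary from Theorem~\ref{thm:main}.

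\begin{proof}[Proof of Corollary~\ref{cor:examples}]
(1) In $Z_{2,h+1}$, contracting $az_0$ and $bz_2$ puts two copies of $Z_{2,h}$ in series between the terminals. Contracting $az_0$, $bz_1$ and $az_2$ puts them in parallel. So every two-terminal series-parallel graph, and hence every graph of treewidth at most $2$, is a minor of some $Z_{2,h}$.

(2) Take any plane drawing of $Z_{5,h+1}$, with $h\ge1$. The outer face of the copy of $K_{2,6}$ on $a,b,z_0,\dots,z_5$ is bounded by a $4$-cycle. Some consecutive $z_{l-1},z_l$ lie strictly inside this cycle, and so does the copy of $Z_{5,h}$ between them. By induction, every drawing of $Z_{5,h}$ has $h$ disjoint nested cycles. The $p$-outerplanar graphs form a minor-closed family, which therefore excludes $Z_{5,p+1}$.

(3) A double fan with a path of at least three vertices is $3$-connected, and a $3$-connected minor of a $2$-sum is a minor of one of the summands. So the closure still excludes a double fan. Every double fan is a minor of some $Z_{k,2}$.

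For the last statement, one direction follows from (3). Conversely, $Z_{k,h}$ is a subgraph of a $2$-sum of double fans, each with the edge $ab$ added. Each such summand is a minor of a longer double fan. So a $3$-connected minor of $Z_{k,h}$ is a minor of a double fan.
\end{proof}

\section{Lower bound for iterated double fans}\label{sec:lower}

In this section and the next, a \emph{rigid} edge has length zero and a capacity so large that no optimal cut uses it. The counting below resembles that of Saks, Samorodnitsky and Zosin \cite{SSZ} for high-dimensional grids.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Fix $k\ge2$. We define acyclic digraphs $D_j$ with terminals $a,b$. The digraph $D_0$ is one edge from $a$ to $b$ of capacity $1$, which we call a \emph{unit edge}. To form $D_{j+1}$, take $k$ copies of $D_j$ with terminals $a_l,b_l$, keeping their source-sink pairs. Add new terminals $a,b$, rigid edges $(a,a_l)$ and $(b_l,b)$ for all $l$, and rigid edges $(b_l,a_{l+1})$ for $l<k$. Add the source-sink pair $(a_1,b_k)$.

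By induction, the underlying graph of $D_j$ is a minor of $Z_{2k,j+1}$, with terminals mapped to terminals. To see this, use $z_0,\dots,z_{2k-1}$ as $a_1,b_1,\dots,a_k,b_k$, and reduce every second copy to a single edge. So the underlying graph of $D_k$ is in $\cF$. It has $k^k$ unit edges and $O(k^k)$ vertices.

A path between the terminals of a copy uses at least one unit edge. A path from a source $a_1$ to its sink $b_k$ passes through all $k$ copies in turn, so it uses at least $k$ unit edges. The total flow in $D_k$ is therefore at most $k^{k-1}$.

In any copy, each unit edge lies on a path between the terminals whose other edges are rigid. To separate $a_1$ from $b_k$, a multicut must therefore contain all unit edges of one of the $k$ copies. By induction, it leaves at most $(k-1)^j$ unit edges in each copy of $D_j$. Its capacity is at least $k^k-(k-1)^k\ge(1-1/e)k^k$. The gap is at least $(1-1/e)k=\Omega(\log n/\log\log n)$.
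\end{proof}

By the rounding argument of Section~\ref{sec:app}, the same lower bound applies to the Lipschitz constant of quasipartitions. So the hypothesis of Theorem~\ref{thm:qp} is also necessary.

\section{Lower bound for concurrent flows in series-parallel digraphs}\label{sec:sp}

\begin{proof}[Proof of Theorem~\ref{thm:sp}]
Fix $k\ge2$. We define instances $H_j$ with terminals $a,b$. The instance $H_0$ has an edge $(a,b)$ of length and capacity $1$, a rigid edge $(b,a)$, and no demands. For $j\ge1$, start from a complete binary tree of depth $k$ with root $a$, and a new vertex $b$.
\begin{itemize}
\item Replace each tree edge from depth $i-1$ to depth $i$ by a copy of $H_{j-1}$, with its first terminal at the parent. Multiply the capacities and demands of this copy by $2^{-i}$, which we call its \emph{scale}.
\item From each leaf to $b$, add a \emph{gate} edge of capacity $2^{-k}$ and length $(k+1)^{j-1}$.
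\item Add a rigid edge from $b$ to every tree vertex.
\item For each leaf $s$ and each $1\le i\le k$, add a demand of $2^{-k}$ from $s$ to the sibling of the depth-$i$ vertex on the path from the root to $s$.
\end{itemize}
The underlying graph is a $2$-sum of graphs that are trees with one added vertex, so it has treewidth at most $2$. The instance $H_k$ has $2^{O(k^2)}$ vertices.

\medskip\noindent\emph{Flows.}
Give the vertices heights so that each non-rigid edge rises by exactly its length. Rigid edges then descend. So, in the whole of $H_k$, the second terminal of any copy of $H_j$ is at distance $(k+1)^j$ from the first.

Consider a demand $(s,t)$ added at step $j$. A path from $s$ to $t$ must at some point go from the tree path between $a$ and $s$ to another tree vertex or to $b$. To do so it uses a gate, or crosses a copy of $H_{j-1}$ forwards, or goes from $a$ to $b$ outside the current copy of $H_j$. Hence $d(s,t)\ge(k+1)^{j-1}$.

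By induction, $\sum_ec(e)\ell(e)=(k+1)^j$ in $H_j$. The sum $T_j$ of demand times distance over an unscaled copy of $H_j$ satisfies $T_j\ge kT_{j-1}+k(k+1)^{j-1}$. Therefore
\[
\frac{T_k}{(k+1)^k}\ge\sum_{i=1}^k\Bigl(\frac k{k+1}\Bigr)^i\ge\frac ke ,
\]
and the maximum concurrent flow in $H_k$ is at most $e/k$.

\medskip\noindent\emph{Cuts.}
Put $L=\lceil\log_2k\rceil+1$ and $\eps=2^{1-L}\le1/k$. Consider a set of non-rigid edges of $H_j$. Let $\cost$ be its capacity, and let $\sep$ be the demand that it separates in $H_j$. Let $\chi=1$ if it separates $a$ from $b$, and $\chi=0$ otherwise. We prove for $j\le k$ that
\begin{equation}\label{eq:sep}
\sep\le(L+2)\,\cost-(2-j\eps)\chi .
\end{equation}
This is clear for $j=0$. Let $j\ge1$. A demand inside a copy of $H_{j-1}$ that is separated in $H_j$ is also separated in that copy. If $\chi=0$, then no new demand is separated, because each leaf reaches $a$ by rigid edges and $b$ reaches every tree vertex. In that case \eqref{eq:sep} follows by summing over the copies.

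Suppose that $\chi=1$. Call a tree edge \emph{closed} if its copy has $\chi=1$. Call it \emph{first} if it is closed and no edge above it is closed. Let $\sigma_1$ be the total scale of the first edges, let $\sigma_2$ be that of the other closed edges, and let $\gamma$ be the fraction of the gates that are cut. Then $\sigma_1+\gamma\ge1$.

A new demand $(s,t)$ is separated only if the gate of $s$ is cut and the tree edge into $t$ is closed. The demands whose edge is closed but not first have total value $\sigma_2$. For a uniformly random leaf $s$, let $X$ be the number of its demands whose edge is first. Reveal the path to $s$ from the root. Whenever a first edge leaves the current vertex, the path takes such an edge with probability at least $1/2$, and after that it meets no more of them. So $\Pr[X\ge l]\le2^{1-l}$. The new demand that is separated is therefore at most
\[
\sigma_2+L\gamma+\sum_{l>L}2^{1-l}=\sigma_2+L\gamma+\eps .
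\]
Put $\eta=2-(j-1)\eps\in[1,2]$. The copies have total cost $\cost-\gamma$, so the induction hypothesis gives
\begin{align*}
\sep&\le\sigma_2+L\gamma+\eps+(L+2)(\cost-\gamma)-\eta(\sigma_1+\sigma_2)\\
&\le(L+2)\,\cost-\eta(\sigma_1+\gamma)+\eps .
\end{align*}
This proves \eqref{eq:sep}. Every cut of $H_k$ thus has sparsity at least $1/(L+2)$. The concurrent gap is at least $k/(e(L+2))=\Omega(\sqrt{\log n}/\log\log n)$.
\end{proof}

\end{document}
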